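# Cell Construction for $q$-Steiner Systems over Every Finite Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** A code of $k$-dimensional subspaces of $\mathbb F_q^n$ with minimum distance $2k-2$ attains the packing bound precisely if it is a $q$-Steiner system $S_q(2,k,n)$. This requires $n\equiv 1$ or $k \pmod{k(k-1)}$. We prove that this condition is sufficient for every prime power $q$ once $n\ge Ck$, where $C$ is an absolute constant. Up to finitely many pairs $(k,n)$, this settles the existence problem for all finite fields simultaneously. In particular, $q$-analogs of projective planes exist for all $q$ and all sufficiently large orders.

## 1. Introduction

Let $q$ be a power of a prime $p$ and let $V=\mathbb F_q^n$. Subspaces of $V$ serve as codewords in random network coding [13], where errors are measured by the *subspace distance* $d_S(U,U')=\dim(U+U')-\dim(U\cap U')$. We write $A_q(n,d;k)$ for the largest number of $k$-dimensional subspaces with pairwise distance at least $d$. The determination of these numbers is the central problem of the area; see [8] for known bounds.

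Most lower bounds start from a lifted maximum rank distance (MRD) code [5, 16] and add further codewords. The coset construction of Heinlein and Kurz [9] is an example. For $d=2k-2$ and $n=3k-3$ it is optimal among the codes that contain a lifted MRD code. Unrestricted optima are much harder to find. In the range $2<d<2\min\{k,n-k\}$ the known values are $A_2(6,4;3)=77$ [10], $A_2(8,6;4)=257$ [7], and those that come from $q$-Steiner systems.

A *$q$-Steiner system* $S_q(t,k,n)$ is a set of $k$-dimensional subspaces of $V$ that covers every $t$-dimensional subspace exactly once. The systems with $t=2$ are the codes attaining the packing bound
$$A_q(n,2k-2;k)\le \frac{(q^n-1)(q^{n-1}-1)}{(q^k-1)(q^{k-1}-1)}.\tag{1}$$
They can exist only if $n\equiv1$ or $k\pmod{k(k-1)}$, see [3, Theorem 6.1]. We call such $n$ *admissible*.

The first non-trivial example, an $S_2(2,3,13)$, was found by computer [2]. Keevash, Sah, and Sawhney [12] then proved, for every $t$, that the divisibility conditions suffice if $n\ge n_0(q,k)$. The dependence on $q$ is tied to their probabilistic method. For $t=2$, their asymptotic count of the systems is a power of $(1+o(1))\genfrac{[}{]}{0pt}{}{n-2}{k-2}_q e^{1-r}$, where $r=\genfrac{[}{]}{0pt}{}{k}{2}_q$. This base is smaller than $1$ unless $n$ has order at least $q^{2k-4}/(k\log q)$. To our knowledge, no system $S_q(t,k,n)$ with fixed $2\le t<k<n$ was known to exist for infinitely many $q$.

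We remove the dependence on $q$ for $t=2$ and obtain a threshold that is linear in $k$.

**Theorem 1.** *There is an absolute constant $C$ with the following property. For every prime power $q$, every $k\ge3$, and every admissible $n\ge Ck$ there exists an $S_q(2,k,n)$. Hence equality holds in (1).*

An admissible $n>k$ is at least $k^2-k+1$, so the condition $n\ge Ck$ is automatic for large $k$.

**Corollary 1.** *For all but finitely many pairs $n>k\ge 3$, and for all prime powers $q$, an $S_q(2,k,n)$ exists if and only if $n\equiv1$ or $k\pmod{k(k-1)}$.*

The proof follows the absorption scheme of [11, 12]. One builds an almost perfect packing, writes the uncovered part as a sparse signed sum of blocks, and absorbs the negative blocks. Local decoding (see also [15]), small generating sets modulo an integer, and the splitting and elimination of signed blocks are taken from these papers. We also use regularity boosting [6], the classical truncation of transversal designs, and Wilson's idea of separating repeated pairs by cosets [17]. Cosets of MRD subcodes appear in [4, 9].

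The new difficulty is that every step may lose only a factor $q^{O(k)}$, while a block contains about $q^{2k-4}$ two-dimensional subspaces. We therefore replace the random packing and the random template of [12] by algebraic configurations in dimension $O(k)$, which we call *cells*. We also keep explicit track of the obstructions modulo powers of $p$.

Section 2 collects the tools. Cells are constructed in Section 3 and cover almost everything away from a fixed subspace $W$. Section 4 treats the part that meets $W$, and Section 5 completes the proof of Theorem 1. Examples and open questions follow in Sections 6 and 7.

## 2. Preliminaries

Throughout, $k\ge3$, and all constants, including those in $O(\cdot)$, are independent of $q$, $k$, and $n$. Dimensions and linear maps are over $\mathbb F_q$ unless stated otherwise. We put $[a]=(q^a-1)/(q-1)$ and $r=\genfrac{[}{]}{0pt}{}{k}{2}_q$. Subspaces of dimension $1$, $2$, $3$, and $k$ are *points*, *lines*, *planes*, and *blocks*. Two subspaces *miss* each other if they intersect trivially.

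We use one standard tail bound. Suppose that $X_1,X_2,\dots$ take values in $[0,M]$, that the expectation of $X_i$ given the past is at most $\mu_i$, and that $\sum\mu_i\le\mu$. Then $\mathbb E\exp(\sum X_i/M)\le\exp((e-1)\mu/M)$, and so
$$\Pr\Big[\sum X_i\ge3\mu\Big]\le e^{-\mu/M}.\tag{2}$$

### 2.1. Chains and boundaries

A *chain* is a formal integer combination of blocks, and a *line vector* is one of lines. Sets are identified with their sums. The *norm* $\|\cdot\|$ is the sum of the absolute values of the coefficients. The *load* of a family of subspaces or point sets is the largest number of members through one point. In chains and line vectors, members are counted with the absolute values of their coefficients.

For a subspace $U$ let $\partial U$ be the set of its lines. By linearity, every chain $\Phi$ has a *boundary* $\partial\Phi$. A *packing* is a set of blocks no two of which share a line. A set of lines is *decomposable* if it is the boundary of a non-negative chain, which is then necessarily a packing. Theorem 1 says that $\partial V$ is decomposable.

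The *degree* $\deg z$ of a line vector $z$ is the combination of points obtained by replacing each line by the sum of its points. We call $z$ *divisible* if $[k-1]$ divides every coefficient of $\deg z$ and $r$ divides the sum of the coefficients of $z$. Boundaries of chains are divisible. So is $\partial V$ for admissible $n$, because $[k]$ and $[k-1]$ are coprime.

**Lemma 1.** *There is a positive integer $\Delta\le q^{O(k)}$ such that the following holds inside every $(k+2)$-dimensional space.*

*(a) For each line $T$, the vector $\Delta T$ is the boundary of a chain of norm $q^{O(k)}$.*

*(b) If $\deg z=0$, then $q^{2k-4}z$ is the boundary of a chain.*

*Proof.* Two lines meeting in dimension $i$ lie in $\lambda_i=\genfrac{[}{]}{0pt}{}{k-2+i}{2}_q$ common blocks. Let $\mathbf N$ be the point-line incidence matrix and $\mathbf J$ the all-one matrix. Then
$$\partial\partial^{\top}=\lambda_0\mathbf J+(\lambda_1-\lambda_0)\mathbf N^{\top}\mathbf N+q^{2k-4}\mathbf I,$$
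which gives (b). This matrix acts as a scalar on the constants, on the image under $\mathbf N^\top$ of the vectors with sum zero, and on $\ker\mathbf N$. The three scalars $\theta_i$ are positive integers of size $q^{O(k)}$. Expanding $\prod_i(\partial\partial^\top-\theta_i\mathbf I)=0$ gives (a) with $\Delta=\theta_0\theta_1\theta_2$. ∎

Let $\Delta_p$ be the largest power of $p$ dividing $\Delta$.

**Lemma 2.** *Let $U$ have dimension $u\ge k$.*

*(a) Modulo any power of $p$, the vector $\partial U$ is the boundary of a chain in $U$.*

*(b) If $z\equiv\partial\Phi\pmod N$ for a chain $\Phi$ in $U$, then this also holds for a chain of norm at most $q^{2u}N^2$ that uses only blocks of $\Phi$.*

*Proof.* The sum of all blocks in $U$ has boundary $\genfrac{[}{]}{0pt}{}{u-2}{k-2}_q\partial U$, and this factor is prime to $p$. For (b), a minimal set of blocks of $\Phi$ generating the same boundaries modulo $N$ has at most $q^{2u}\log_2N$ elements. ∎

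### 2.2. Lifted MRD codes and their truncations

Let $U$ miss $E$. For a linear map $g:U\to E$, the graph $U^g=\{u+g(u):u\in U\}$ is a *lift* of $U$ along $E$. For a set $G$ of lines of $U$, let $G^E$ be the set of all their lifts. The set $T^E$ of lifts of a single line $T$ is its *fibre*. It depends only on $T+E$.

Suppose that $\dim E\ge\dim U\ge s$. Identify $E$ with a field and embed $U$ in this field. The Gabidulin code $\mathcal G_s$ consists of the maps $x\mapsto\sum_{i<s}a_ix^{q^i}$ with $a_i\in E$. Counting roots shows that restriction is a bijection $\mathcal G_s\to\operatorname{Hom}(S,E)$ for every $s$-dimensional $S\le U$. Thus the lifts of $U$ by $\mathcal G_1$ partition the points of $U\oplus E$ outside $E$. The lifts by any coset of $\mathcal G_2$ cover each line of $(\partial U)^E$ exactly once.

**Lemma 3.** *Let $U$ miss $E$, where both have dimension at least $\kappa\ge3$. Then $(\partial U)^E$ is a disjoint union of sets $\partial X$ with $\dim X\ge\kappa$ such that the following holds. Of the lines of $(\partial U)^E$ through any point, at most a fraction $|E|^{-1/6}$ lie in members $X$ with $\dim X>\kappa$.*

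*Proof.* Let $u=\dim U$ and take an auxiliary space $E'$ of dimension $u-\kappa$. Lift $U$ along $E\oplus E'$ by $\mathcal G_2$ and intersect all lifts with $U\oplus E$. This partitions $(\partial U)^E$ into members of dimension at least $\kappa$.

A point outside $E$ lies in $|E|q^{u-\kappa}$ members $X$ and on $|E|[u-1]$ lines of $(\partial U)^E$. Summing over these members gives
$$\sum_X\big([\dim X-1]-[\kappa-1]\big)=|E|\,[u-\kappa].$$
If $\dim X>\kappa$, the summand is at least $[\dim X-1]/2$. Hence the fraction in question is at most $2[u-\kappa]/[u-1]\le q^{2-\kappa}$.

Now split $E$ into $s=\lfloor\dim E/\kappa\rfloor$ summands of dimension at least $\kappa$. Apply this step along one summand after the other, each time to all current members. Members of dimension $\kappa$ produce only members of dimension $\kappa$. The final fraction is therefore at most $q^{-s(\kappa-2)}\le|E|^{-1/6}$. ∎

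### 2.3. Cosets and labels

**Lemma 4.** *Let $F$ be an extension field of $\mathbb F_q$ with $\dim F\ge4\dim U$, and let $\phi:U\to F$ be linear with $\dim\ker\phi\le1$. There is a linear map $\psi:U\to F$ such that $\phi|_T,\psi|_T$ is an $F$-basis of $\operatorname{Hom}(T,F)$ for every line $T\le U$. If $\phi$ is injective, there is also a linear map $\eta:U\to F$ such that the elements $\xi_T\in F$ defined by $\eta|_T\in\xi_T\psi|_T+F\phi|_T$ are pairwise distinct.*

*Proof.* A random $\psi$ fails on a given line with probability $1/|F|$, and there are fewer than $|F|^{1/2}$ lines.

Let $\phi$ be injective and $T\ne T'$. Then $\xi_T-\xi_{T'}$ is an $F$-linear function of $\eta$. It is non-zero at any $\mathbb F_q$-valued $\eta$ that vanishes on $T$ but not on $T'$, since $\eta|_{T'}$ then has rank one and is not in $F\phi|_{T'}$. Thus a random $\eta$ fails on a given pair with probability $1/|F|$. ∎

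Let $\phi$ be injective and let $Z$ be an $F$-vector space missing $U$. Every lift of a line $T\le U$ along $Z$ has the form $T^{v\phi+a\psi}$ with unique $v,a\in Z$. We call $a$ its *label* and write $(T,a)$ for the set of lifts with label $a$. For a block $B\le U$ and $a,b\in Z$, define the packing $B(a,b)=\{B^{v\phi+a\psi+b\eta}:v\in Z\}$. Then
$$\partial B(a,b)=\sum_{T\le B}(T,a+\xi_Tb).\tag{3}$$

Fix an integer $\ell=O(k)$ such that $\ell\ge4k$ and $\Delta_p$ divides $q^\ell$.

**Lemma 5.** *Let a block $B$ miss $Z$, where $\dim Z\ge\ell$, and let $T\le B$ be a line. Modulo $\Delta_p$, the fibre $T^Z$ is the boundary of a chain of norm at most $2|Z|^2$ consisting of lifts of $B$ along $Z$.*

*Proof.* Identify $Z$ with a field. By (3), the chain $\sum_{a\in Z}\big(B(a,0)-B(-\xi_Ta,a)\big)$ has boundary $T^Z-|Z|\cdot(T,0)$. ∎

### 2.4. Removing multiplicities

The next lemma is a version of splitting and elimination [11, 12] in which all losses are polynomial.

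**Lemma 6.** *There is a constant $c_0$ with the following property. Let $d\ge k$ and $\dim V=n\ge2c_0d$. Let $W\le V$ with $\dim W\le n-c_0d$, and let $W^*\in\{0,W\}$. Suppose that disjoint sets of lines, called classes, are given such that*

- *each class spans a space of dimension at most $d$;*
- *no line missing $W^*$ lies in the spans of two classes;*
- *each point outside $W^*$ is on at most $q^{n-c_0k}$ lines that belong to no class.*

*Let $\Phi$ be a chain of load at most $q^{n-c_0d}$ whose blocks miss $W^*$, and call the lines of these blocks old. Then there is a chain $\Phi'$ with coefficients $0,\pm1$ such that $\partial\Phi'=\partial\Phi$, $\|\Phi'\|\le q^{O(k)}\|\Phi\|$, and the following holds.*

*(a) An old line $T$ lies in exactly $|\partial\Phi(T)|$ blocks $B$ of $\Phi'$. They have the sign of $\partial\Phi(T)$ and satisfy $B\cap W=T\cap W$.*

*(b) Every other line in a block of $\Phi'$, called new, lies in exactly one positive and one negative block. The new lines belong to classes, and no two belong to the same class.*

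We defer the proof to the appendix.

## 3. The cell construction

We want a small decomposable set of lines that stays decomposable when certain lifts of any one of its lines are deleted. By (3), the first step is a problem about labels alone.

### 3.1. Partitions into tracks

Let $F$ be a field of order $Q$, let $\xi_1,\dots,\xi_r\in F$ be distinct, and let $Z$ be an $F$-vector space. A *ray* is a set $F^*e$ with $0\ne e\in Z$. A *track* is a set $\{(j,a+\xi_jb):1\le j\le r\}$ with $a,b\in Z$. We call $\{j\}\times Z$ the $j$th *row*.

**Lemma 7.** *Let each of $R_1,\dots,R_r\subseteq Z$ be a union of exactly $N\ge1$ rays, and let $|Z|>4r^3NQ^6$. Then $\{(j,a):a\notin R_j\}$ can be partitioned into tracks.*

*Proof.* We first exchange two rays in a single row $i$. Put $t=\xi_j-\xi_i$, so that tracks are given by affine functions of $t$. Let $e,u,e',u'\in Z$ be independent over $F$. For $c\in F^*$ put $v_c=ce+u$ and $v'_c=ce'+u'$, and let
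$$S=\{ce+\gamma u\}\cup\{\beta v'_c+\gamma v_c\},\qquad c,\beta\in F^*,\ \gamma\in F.$$
With the same ranges, consider the four families of tracks
$$ce+(\gamma+t)u\quad(\gamma\ne0),\qquad ce'+tu',$$
$$\beta v'_c+(\gamma+t)v_c\quad(\gamma\ne-\beta),\qquad(\beta+t)v'_c-\beta v_c.$$
For $t=0$ they cover $(S\setminus F^*e)\cup F^*e'$ exactly once.

Now let $t\ne0$. The first family covers the first part of $S$ except for the vectors $tv_c$. The third covers the second part except for the vectors $\beta v'_c+\gamma v_c$ with $\beta+\gamma=t$. The fourth covers all these exceptions apart from the vectors $tv'_c$, which are covered by the second. So in every row other than $i$, the set $S$ is covered exactly once.

Let $R=\bigcup R_j$. The sets $R\setminus R_j$ all consist of the same number of rays, which is less than $rN$. We cover them in rounds, each of which treats one ray $F^*e'_i\subseteq R\setminus R_i$ for every $i$.

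In a round, choose $a,b,u_i,u_i'\in Z$ independently and uniformly. Put $e_i=a+\xi_ib$ and form $S_i$ from $e_i,u_i,e'_i,u'_i$ as above. Each of the at most $Q^3$ elements of $S_i$ is uniform. So is its difference with any element of $S_j$ for $j\ne i$. Except with probability at most $4r^3NQ^6/|Z|<1$, the quadruples are therefore independent, and the $S_i$ avoid each other, $R$, and the sets of earlier rounds.

Use the above tracks for every $i$, together with the tracks $j\mapsto c(a+\xi_jb)$ for $c\in F^*$. In row $i$ they cover exactly $F^*e'_i\cup\bigcup_jS_j$. After the last round the uncovered set is the same in all rows, and constant tracks cover it. ∎

### 3.2. Cells

Let $A=X\oplus E$ with $\dim X=k+2$ and $\dim E=c_1k$, where $c_1\ge6c_0+6$ is a large integer constant. Apply Lemma 3 to $X$ and $E$ with $\kappa=k$. Let $\mathcal P$ be the packing formed by the members of dimension $k$, and put $G=\partial\mathcal P$.

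**Lemma 8.** *If $c_1$ is large enough, there is an integer $N\le q^{O(k)}$ such that $N\cdot G-\Delta T_0$ is the boundary of a non-negative chain for every $T_0\in G$.*

*Proof.* Call the lifts of $X$ by $\mathcal G_4$ *sections*, and call a section *good* if all its lines are in $G$. A line $T\in G$ lies in $N_0=|E|^2$ sections. Let $N_T$ of them be good.

In a random section through $T$, the lift of any other line of $X$ is uniform once the lift of a suitable point on it is fixed. By Lemma 3, this lift is outside $G$ with probability at most $[k+1]|E|^{-1/6}$. Hence $N_0-N_T\le q^{O(k)}|E|^{-1/6}N_0$, where the implied constant does not depend on $c_1$.

Let $M\le q^{O(k)}$ be twice the total norm of the chains from Lemma 1(a) for all lines of a $(k+2)$-dimensional space. In a good section $S$, take every block $\Delta M$ times and add $e_{S,T}$ times the chain for each line $T$. If the $e_{S,T}$ are integers with $|e_{S,T}|\le2$, the result is non-negative. Its boundary is $\Delta\sum_{T\le S}(rM+e_{S,T})T$.

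Put $N=\Delta rMN_0$ and sum over the good sections. For each $T\in G$ we need $\sum_Se_{S,T}$ to equal $rM(N_0-N_T)$, or one less if $T=T_0$. This is possible, since $rM(N_0-N_T)\le N_T$ for large $c_1$. ∎

Fix a field $F$ with $\dim F=4\dim A$. Fix an $F$-vector space $Z$ with $|Z|>4r^3N|F|^6$ and $\ell\le\dim Z=O(k)$, and regard it as an $\mathbb F_q$-subspace of $V$. A *cell* is a set $\iota(G)^Z$, where $\iota:A\to V$ is a linear embedding whose image misses $Z$. Its span has dimension at most
$$d:=\dim A+\dim Z=O(k).$$

**Lemma 9.** *Every cell is decomposable. If the lines $T$ of a block $B$ lie in pairwise disjoint cells $C_T$, then $\big(\bigcup_TC_T\big)\setminus\partial B$ is decomposable.*

*Proof.* For the first claim, lift each block of $\iota(\mathcal P)$ by $\mathcal G_2$.

For the second, note that $B$ misses $Z$. Choose an injective $\phi$ and maps $\psi,\eta$ on $B$ as in Lemma 4. Let $\Sigma\subseteq Z$ be a union of $\Delta$ rays, and let $a_0\in\Sigma$. Transport the three maps to $B_0=B^{-a_0\psi}$. The packing $\bigcup_{a\in\Sigma}B_0(a,0)$ contains $B$ and has boundary $\sum_{T_0\le B_0}\sigma(T_0)$, where
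$$\sigma(T_0)=\bigcup_{a\in\Sigma}(T_0,a).$$
Each $T_0$ lies in the same cell as the corresponding line of $B$. It therefore suffices to decompose this cell with $\sigma(T_0)$ removed.

Identify $A$ with its image. Replacing $A$ by a lift along $Z$ does not change the cell, so we may assume that $T_0\in G$. Extend $\phi|_{T_0}$ to an injective map $A\to F$ and apply Lemma 4 to $A$. Over $T_0$, the new labels are a fixed non-zero multiple of the previous ones. Hence $\sigma(T_0)$ still consists of the lifts with label in $\Sigma$.

Take the chain of Lemma 8, which has norm at most $N|G|$. Give each of its blocks $B'$, counted with multiplicity, its own ray outside $\Sigma$. Use the packings $B'(a,0)$ with $a$ in this ray. Together with $\sigma(T_0)$, they occupy exactly $N$ rays of labels over every $T\in G$. For each $P\in\mathcal P$, Lemma 7 and (3) cover the remaining lifts of the lines of $P$ by packings $P(a,b)$. ∎

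### 3.3. A multilevel arrangement of cells

From now on a subspace $W$ of dimension $m$ is fixed. A subspace is *ordinary* if it misses $W$, and *special* otherwise.

**Lemma 10.** *Let $Z\le W\le V$ with $m\ge4d$ and $n\ge m+k+2$. There are disjoint decomposable sets of ordinary lines, called pieces, some of which are designated cells. Each piece is a union of fibres along $Z$ and spans a space of dimension at most $d$. Moreover:*

*(a) the ordinary lines in no piece have load at most $2q^{n-m/18}$;*

*(b) the ordinary lines in none of the cells have load at most $\frac12q^{n-c_0k}$;*

*(c) no ordinary line lies in the spans of two of the cells.*

*Proof.* Write $V=V_0\oplus W$ and $W=E_1\oplus E\oplus E_2\oplus Z$ with $\dim E_1,\dim E_2\ge m/3$. The ordinary lines are obtained from those of $V_0$ by lifting along the four summands in turn.

Apply Lemma 3 to $V_0$ and $E_1$ with $\kappa=k+2$, and keep the members $X$ of dimension $k+2$. For each of them, $(\partial X)^E$ consists of a copy $G_X$ of $G$ and of sets $\partial X'$ with $\dim X'>k$.

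The lifts of $X\oplus E$ along $E_2$ by $\mathcal G_2$ partition $G_X^{E_2}$ into copies of $G$. Their lifts along $Z$ are the cells. For each $X'$, apply Lemma 3 along $E_2$ with $\kappa=k$. The resulting blocks $B$ give the other pieces $(\partial B)^Z$.

At any point, the fraction of ordinary lines in no piece is at most $|E_1|^{-1/6}+|E_2|^{-1/6}$. The fraction in no cell is at most $|E_1|^{-1/6}+|E|^{-1/6}$. This gives (a) and (b). An ordinary line in the span of a cell determines $X$ by its projection to $V_0\oplus E_1$. Its image modulo $Z$ then determines the element of $\mathcal G_2$, which gives (c). ∎

## 4. Covering the special lines

Blocks that cover special lines also cover ordinary ones. Modulo $\Delta_p$, we need these ordinary lines to form a boundary of ordinary blocks.

In this section we work in a space $Y\ge W$. Write $z\sim z'$ if $z-z'=\partial\Phi+\Delta_pw$, where the chain $\Phi$ and the line vector $w$ involve only ordinary subspaces of $Y$. In particular, $z$ and $z'$ then agree on all special lines.

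**Lemma 11.** *Let $U$ be a block meeting $W$ in a point $J$. Let $Z'$ miss $U+W$, where $\ell\le\dim Z'\le\dim Y-m-k$. Identify $Z'$ with a field, and let $\phi:U\to Z'$ be linear with kernel $J$. Then*
$$\sum_{a\in Z'}\partial U^{a\phi}\ \sim\sum_{J\le T\le U}T^{Z'}.$$

*Proof.* Take $\psi$ from Lemma 4. The blocks $U^{a\phi+b\psi}$ have total boundary $\sum_{T\le U}T^{Z'}$. Those with $b\ne0$ are ordinary, because $(U+Z')\cap W=J$ and $\psi(J)\ne0$. A line $T\le U$ not containing $J$ misses $W+Z'$. It lies in a block missing $W+Z'$, so $T^{Z'}\sim0$ by Lemma 5. ∎

**Lemma 12.** *There is a constant $c_2\ge3$ with the following property. Let $m\ge\ell$ and $n'=\dim Y\ge c_2m$, where $m\equiv n'\equiv1\pmod{k-1}$. Let $S$ be either the set of all special lines of $Y$, or the set of those not contained in $W$. Then there is a packing $\mathcal Q$ of special blocks with $\partial\mathcal Q\sim S$.*

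*Proof.* The implied constants below do not depend on $c_2$.

*Step 1: a spread at each special point.* Write $Y=W\oplus Z_0\oplus Y_1$ with $\dim Z_0=2(m-1)$, and put $Y_0=W\oplus Z_0$. Let $\mathbb K$ be the field of order $q^{k-1}$, and identify $Z_0$ with an extension field of $\mathbb K$.

For each point $J\le W$ we make $Y/J=W/J\oplus Z_0\oplus Y_1$ into a $\mathbb K$-vector space. The structure on $W/J$ is arbitrary. The structure on $Y_1$ is transported by a uniformly random element of $\operatorname{GL}(Y_1)$, chosen independently for each $J$. Let $\mu_J$ denote multiplication by $\mu\in\mathbb K$ on $Y_1$. For $\nu\notin\mathbb F_q$ and $v\ne0$, the vector $\nu_{J'}v$ is uniform on $Y_1\setminus\mathbb F_qv$. Taking expectations, we can therefore fix the structures so that
$$|\ker(\mu_J-\nu_{J'})|\le q^{O(m)}\qquad(J\ne J',\ \mu\in\mathbb K,\ \nu\in\mathbb K\setminus\mathbb F_q).\tag{4}$$

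A *$J$-cone* is the preimage in $Y$ of a space $\mathbb Kv\le Y/J$ with $v\notin Y_0/J$. It is a block meeting $Y_0$ in $J$. If an ordinary line with basis $v,v'$ lies in a $J$-cone, then the $Y_1$-components satisfy
$$v_1'=\nu_Jv_1\quad\text{for some }\nu\in\mathbb K\setminus\mathbb F_q.\tag{5}$$
By (4), only $q^{O(m)}$ cones share a line with another cone. Let $\mathcal C$ be the packing formed by all remaining cones.

The $J$-cones split into the families $\{\mathbb K(v+a):a\in Z_0\}$. Lemma 11 applies to each family, with $Z'=Z_0$ and $\phi(\lambda v)=\lambda$. Summing over all families and all $J$, the boundary of the sum of all cones is equivalent under $\sim$ to the set of lines that meet $Y_0$ in a single point outside $Z_0$.

The points of $Y_0$ outside $Z_0$ are partitioned by $W$ and further lifts $W'$ of $W$. The lines that meet $Y_0$ in a single point of $W'$ form the vector $\sum_H(\partial H-\partial W')$. Here $H$ runs over the $(m+1)$-dimensional spaces with $H\cap Y_0=W'$. These spaces are ordinary, so the vector is $\sim0$ by Lemma 2(a). Thus
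$$\partial(\text{all cones})\sim S\setminus\partial Y_0.\tag{6}$$

*Step 2: a signed cover inside $Y_0$.* Let $z=\partial Y_0$ or $z=\partial Y_0-\partial W$, according to the choice of $S$. The ordinary lines of $Y_0$ form $(\partial Z_0)^W$, so $z\sim S\cap\partial Y_0$ by Lemma 5. By Lemma 2 we can write
$$z=\partial\Phi_1+q^{k-2}\Delta_pw,$$
where $\Phi_1$ and $w$ have norm $q^{O(m)}$. At special points the degrees of $z$, and hence those of $w$, are divisible by $[k-1]$.

We claim that, on the special lines, $q^{k-2}w$ agrees with the boundary of a chain $\Phi_2$ of norm $q^{O(m)}$. First cancel each line $T\le W$ with a multiple of a block that meets $W$ in $T$. Then make the degree zero at each special point $J$ with a multiple of a block that meets $W$ in $J$.

What remains at $J$ is a sum of differences $T-T'$ of lines through $J$. By inserting a third line we may assume that $T,T'$ lie in a $(k+1)$-dimensional space meeting $W$ in $J$. In this space, take the blocks through $T$ minus the blocks through $T'$. On the special lines their boundary is $q^{k-2}(T-T')$. This proves the claim, and $\Phi_0=\Phi_1+\Delta_p\Phi_2$ satisfies $\partial\Phi_0\sim z$.

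*Step 3: elimination.* Let $\Phi$ be the sum of $\Phi_0$ and the cones outside $\mathcal C$. It has norm $q^{O(m)}$, and $\partial(\mathcal C+\Phi)\sim S$ by (6). In particular, $\partial\Phi$ takes only the values $0$ and $1$ on special lines.

Apply Lemma 6 in $Y$, with $W^*=0$ and with $k$ in place of $d$. The special lines of each cone in $\mathcal C$ form a class. Each ordinary line in no cone of $\mathcal C$ forms a class by itself. Every point is on only $q^{O(m)}$ other lines, so the hypotheses hold for large $c_2$.

Let $\mathcal Q$ be the sum of $\mathcal C$ and the special part of $\Phi'$. Then $\partial\mathcal Q\sim S$. By Lemma 6(a), the ordinary lines of the special blocks of $\Phi'$ are new. Hence no two positive blocks of $\mathcal Q$ share an ordinary line.

For the same reason, all lines of a negative block $B$ of $\mathcal Q$ are new. Lines in $W$ belong to no class, so $B\cap W$ is a point $J$. The lines of $B$ through $J$ lie in distinct cones of $\mathcal C$, which we *reserve* for $B$. Different negative blocks reserve different cones.

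*Step 4: switching.* We remove the $q^{O(m)}$ negative blocks one at a time by a lifted version of regulus switching. We maintain that $\partial\mathcal Q\sim S$, and that two positive blocks sharing an ordinary line have a common special point.

Let $B$ and $J$ be as above. Let $\mathcal A$ be the set of cones reserved for $B$. Let $\mathcal B$ be the set of preimages of the spaces $\lambda(B/J)$ for $\lambda\in\mathbb K^*/\mathbb F_q^*$. Distinct points $x$ of $B/J$ have distinct spans $\mathbb Kx$. Hence $\mathcal A$ and $\mathcal B$ cover the same lines through $J$, each exactly once.

Fix a field $F'\supseteq\mathbb K$ with $\ell\le\dim F'=O(k)$. For each $U\in\mathcal B$ fix a linear map $\phi:U\to F'$ with kernel $J$. Choose a uniformly random $\mathbb K$-linear map $\theta:F'\to Y/J$. We require that $\theta$ is injective modulo $\mathbb Kx+\mathbb Kx'+W/J$ for all $x,x'\in B/J$. Let $Z'$ be a complement of $J$ in the preimage of $\theta(F')$, and identify $Z'$ with $F'$ through $\theta$.

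We subtract from $\mathcal Q$ the preimages of the spaces $\mathbb K(x+\theta a)$, where $a\in F'$ and $x$ runs over representatives of the points of $B/J$. These are pairwise distinct. We add the blocks
$$B^{a\phi}\quad(a\in F'),\qquad U^{\phi^q+a\phi}\quad(a\in F',\ U\in\mathcal B\setminus\{B\}).$$
By Lemma 11, the two families have equivalent boundaries. The block $B$ is cancelled.

We require further that the subtracted blocks with $a\ne0$ are unreserved cones of $\mathcal C$ that are still present. Only $q^{O(m)}$ spread elements are excluded, and $x+\theta a$ is uniform. So the requirements made so far fail with probability at most $q^{O(m)-n'}$.

It remains to check the ordinary lines of the added blocks other than $B$. The map defining such a block has a kernel of dimension at most one modulo $J$. Thus, modulo $J$, the line has a basis $u+\theta b$, $u'+\theta b'$ with $b\ne0$. There are $q^{O(k)}$ possibilities for $(u,u',b,b')$, and they do not depend on $\theta$.

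Since $\theta b$ is uniform, the line lies in one of the $q^{O(m)}$ earlier positive blocks outside $\mathcal C$ with probability at most $q^{O(m)-n'}$. Moreover, either $\theta b'$ is uniform and independent of $\theta b$, or $\theta b'=\mu\theta b$ for a fixed $\mu\in\mathbb K$. In both cases, (4) and (5) give the same bound for the probability that the line lies in a $J'$-cone with $J'\ne J$. Hence a suitable $\theta$ exists for large $c_2$.

At the end $\mathcal Q$ is non-negative. If two of its blocks shared a line, they would have a common special point and hence a common special line. This contradicts $\partial\mathcal Q\sim S$, so $\mathcal Q$ is a packing. ∎

## 5. Completing the packing

### 5.1. Sparse integer solutions

**Lemma 13.** *Let $(S_i)$ be a family of non-empty sets of at most $\sigma$ ordinary points, with load at most $D$, where $D\ge1$ and $\sigma q^{k+5}\le q^{n-m}$. There are $(k+2)$-dimensional spaces $A_i$, missing $x+W$ for all $x\in S_i$, such that the sets $S_i^+=\bigcup_{x\in S_i}(x+A_i)$ have load at most $\sigma^2q^{O(k)}D$.*

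*Proof.* Choose the $A_i$ in turn. Call a point *full* if it lies in at least $\sigma^2q^{2k+9}D$ earlier sets $S_j^+$. There are at most $q^nD$ sets, each with at most $\sigma q^{k+3}$ points. So at most $q^{n-k-6}/\sigma$ points are full.

Let $A_i$ be the image of a random linear map $\theta:\mathbb F_q^{k+2}\to V$. Each vector $v+\theta a$ with $v\in x\in S_i$ and $a\ne0$ is uniform. With probability at least $1/2$, none of these vectors lies in $W$ or in a full point. We fix such a choice. A full point is then used again only by the sets $S_i$ containing it. ∎

**Lemma 14.** *Let $n-m$ be at least a large constant times $k$, and let $0\le s\le n/2$. Let $L$ be a divisible vector of ordinary lines with load at most $q^{n-2s}$. Suppose that $L\equiv\partial\Phi_p\pmod{\Delta_p}$ for a chain $\Phi_p$ of ordinary blocks with load at most $q^{n-s}$. Then $L$ is the boundary of a chain of ordinary blocks with load at most $q^{n-s+O(k)}$.*

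*Proof.* We first find a solution over $\mathbb Z[1/p]$ whose support has load $q^{n-s+O(k)}$. Call a family of line vectors *thin* if the point sets covered by their supports have such a load.

Let $x,a$ be points of a plane $\Pi$, and let $P_x$ be the set of lines of $\Pi$ through $x$. Then
$$\deg\frac{P_x-P_a}{q}=x-a,\qquad\deg\frac{(q+1)P_a-\partial\Pi}{q}=(q+1)a.\tag{7}$$
Similarly, in a $(k+1)$-dimensional space take the blocks through $x$ minus those through $a$, and divide by $q^{k-1}$. The boundary has degree $[k-1](x-a)$.

Number the ordinary points $1,2,\dots$ and put $h(y)=\lceil y/2\rceil$. Apply Lemma 13 to the sets $\{y,h(y)\}$, which have load at most $3$. Passing through a point of the attached space, we obtain line vectors $\tau_y,\alpha_y$ and chains $\Theta_y$ with
$$\deg\tau_y=y-h(y),\qquad\deg\alpha_y=(q+1)y,\qquad\deg\partial\Theta_y=[k-1](y-h(y)).$$
We take $\tau_1=0$. Each point is involved for only $q^{O(k)}$ values of $y$.

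Since $L$ is divisible, subtracting a multiple of the boundary of one ordinary block makes its coefficient sum zero. Subtracting multiples of the $\partial\Theta_y$ then makes its degree zero. The support of the resulting vector $L'$ has load at most $q^{n-2s+O(k)}$.

Choose a point $y_T$ on each line $T$ of this support. Let $\Gamma$ be the set of pairs $(h^j(x),h^j(y_T))$ with $x\le T$ and $j\ge0$. Apart from the pair $(1,1)$, each point occurs in at most
$$\sum_{j\ge0}\min\{2^jq^{n-2s+O(k)},\,2^{2-j}q^n\}\le q^{n-s+O(k)}$$
pairs. Lemma 13 and (7) give a thin family of vectors $\varepsilon_{x,y}$, for $(x,y)\in\Gamma$, with degree $x-y$. We take $\varepsilon_{x,x}=0$. Now consider the vectors
$$T-\alpha_{y_T}-\sum_{x\le T}\varepsilon_{x,y_T},\qquad\varepsilon_{x,y}-\varepsilon_{h(x),h(y)}-\tau_x+\tau_y,\qquad\alpha_y-\alpha_{h(y)}-(q+1)\tau_y.\tag{8}$$
Each has degree zero and involves $q^{O(1)}$ lines. Every non-zero $\varepsilon_{x,y}$ occurs in $O(1)$ of them, and every $\tau_y$ or $\alpha_y$ in at most $q^{n-s+O(k)}$. So they form a thin family.

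Modulo the vectors (8), $L'$ is a combination of $\alpha_1$ and the $\tau_y$ with $y\ne1$. The degrees of these are linearly independent, and $\deg L'=0$. Hence $L'$ is a combination of the vectors (8).

Apply Lemma 13 to the point sets of the non-zero vectors (8). Let $z$ be one of them, and choose a point $a$, a line $T_a$, and a plane $\Pi$ with $a\le T_a\le\Pi$ in its attached space $A_z$. By (7), there are vectors $e_x$ in $x+T_a$ with degree $x-a$, and a vector $\alpha$ in $\Pi$ with degree $(q+1)a$. As $\deg z=0$,
$$z=\sum_Tz(T)\Big(T-\alpha-\sum_{x\le T}e_x\Big).$$
Each bracket has degree zero and lies in $T+\Pi$, which has dimension $5\le k+2$. By Lemma 1(b), it is a boundary over $\mathbb Z[1/p]$ inside the ordinary space $T+A_z$. This gives the desired solution over $\mathbb Z[1/p]$.

Reduce this solution modulo $\Delta/\Delta_p$ and combine it with $\Phi_p$ by the Chinese remainder theorem. We obtain an integer chain $\Phi_1$ of load $q^{n-s+O(k)}$ with $L\equiv\partial\Phi_1\pmod\Delta$. Finally, apply Lemma 13 and Lemma 1(a) to the lines of $(L-\partial\Phi_1)/\Delta$, counted with multiplicity. ∎

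### 5.2. Proof of Theorem 1

Recall that $d=O(k)$. Choose $m\equiv1\pmod{k-1}$ with $c_3k\le m\le(c_3+1)k$, where $c_3$ is a large constant, and let $C$ be large in terms of $c_3$. Fix $Z\le W\le V$ with $\dim W=m$, and take the pieces from Lemma 10.

*The special lines.* Let $u$ be a multiple of $k-1$ with $c_2m\le u\le2c_2m$. As in [1], we partition the points of $V/W$ into subspaces. While the remaining space has dimension at least $2u$, we cover the points outside a subspace of codimension $u$ by lifts from $\mathcal G_1$. All parts have dimensions in $[u,2u)$, and these are divisible by $k-1$ because $n\equiv m\pmod{k-1}$. Let $Y_1,Y_2,\dots$ be their preimages in $V$.

Apply Lemma 12 to each $Y_i$, including the lines inside $W$ only for $i=1$. The union $\mathcal Q$ of the resulting packings is a packing that covers every special line. Let $R_i$ be the set of ordinary lines covered in $Y_i$, and put $R=\bigcup R_i$.

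We have $R_i\sim0$ in $Y_i$, and every ordinary point lies in just one $Y_i$. By Lemma 2(b), $R$ is therefore congruent modulo $\Delta_p$ to the boundary of a chain of ordinary blocks with load $q^{O(m)}$.

*Discarding pieces.* Move the packing in each $Y_i$ by an independent random automorphism of $Y_i$ that fixes $W$ pointwise. This preserves the properties above. With $n'=\dim Y_i$, we have $|R_i|\le q^{m+n'+2k}$. The group is transitive on the at least $q^{2n'-4}$ ordinary lines of $Y_i$. Thus a given line lies in $R$ with probability at most $q^{-m}$.

Discard all pieces that meet $R$. For a fixed point, let $X_i$ count the lines through it that lie in pieces meeting $R_i$. The $X_i$ are independent and at most $q^{O(m)}$, and their expectations sum to at most $q^{n+2d-m}$. By (2), there is an outcome in which the discarded lines have load at most $3q^{n+2d-m}$.

*The uncovered lines.* Let $L^*$ be the set of ordinary lines outside the remaining pieces. It contains $R$, is a union of fibres along $Z$, and has load at most $q^{n-m/20}$. With $L=L^*-R$ we have
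$$\partial V=\partial\mathcal Q+(\text{remaining pieces})+L.\tag{9}$$
Since $n$ is admissible and the pieces are decomposable, $L$ is divisible.

Choose one line in each fibre of $L^*$, extend these lines to ordinary blocks by Lemma 13, and apply Lemma 5. Since $|Z|=q^{O(k)}$, this writes $L^*$ modulo $\Delta_p$ as the boundary of a chain of ordinary blocks with load $q^{n-m/20+O(k)}$. Together with the chain for $R$, this verifies the hypotheses of Lemma 14 with $s=m/40$. Hence $L=\partial\Phi$ for a chain $\Phi$ of ordinary blocks with load at most
$$q^{n-m/40+O(k)}\le q^{n-c_0d}.$$
Here we used that the terms $O(k)$ do not depend on $c_3$.

*Absorption.* Apply Lemma 6 with $W^*=W$ and with the remaining cells as classes. Its hypotheses follow from Lemma 10(b) and (c), the bound on the discarded lines, and the fact that an ordinary point is on at most $q^m$ special lines.

Since $L\ge0$, the negative blocks of $\Phi'$ contain only new lines. All their lines therefore lie in pairwise distinct cells. Substitute $L=\partial\Phi'$ into (9), and group each negative block with the cells containing its lines. By Lemma 9, each group is the boundary of a non-negative chain. So are all other terms in (9). Hence $\partial V$ is decomposable. ∎

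## 6. Examples

### 6.1. $d=4$, $k=3$, and general field sizes $q$

For every $n\ge3C$ with $n\equiv1$ or $3\pmod6$, a $q$-Steiner triple system exists over every finite field. Consequently,
$$A_q(n,4;3)=\frac{(q^n-1)(q^{n-1}-1)}{(q^3-1)(q^2-1)}\qquad\text{for all }q.$$

### 6.2. $n=k^2-k+1$ and $n=k^2$

The systems $S_q(2,k,k^2-k+1)$ and $S_q(2,k,k^2)$ are the $q$-analogs of projective planes of order $k-1$ and of affine planes of order $k$. Both exist for all $q$ as soon as $k\ge C+1$. By contrast, the Bruck–Ryser theorem excludes infinitely many orders of ordinary projective planes.

### 6.3. Comparison with the MRD bound

Let $n\ge2k$. Etzion and Silberstein [4, Theorem 10] proved that a code with distance $2k-2$ that contains a lifted MRD code has at most $q^{2(n-k)}+A_q(n-k,2k-4;k-1)$ codewords. By the packing bound, this is less than $q^{2(n-k)}+\frac83q^{2n-4k+2}$. The codes of Theorem 1 have at least $q^{2(n-k)}+q^{2n-3k+1}$ codewords. For these parameters, no optimal code contains a lifted MRD code.

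## 7. Conclusion

Apart from finitely many pairs $(k,n)$, the existence of $S_q(2,k,n)$ is decided by a congruence that does not involve $q$. The constant $C$ is effective, but we have not computed it and the proof gives a large value. In particular, the method says nothing about the $q$-analog $S_q(2,3,7)$ of the Fano plane, whose existence remains open; see [14].

Two further questions arise. Is there, for each $t\ge3$, a constant $C_t$ such that the divisibility conditions for $S_q(t,k,n)$ suffice whenever $n\ge C_tk$? The main missing ingredient appears to be a replacement for the spreads in Section 4. Secondly, one would like to know $A_q(n,2k-2;k)$ when $n$ is large but not admissible. This requires an understanding of the smallest possible sets of uncovered lines.

## Appendix: Proof of Lemma 6

Write $\Phi$ as a sum of $\|\Phi\|$ signed blocks, called terms. For each old line $T$, pair positive with negative terms containing $T$ until $|\partial\Phi(T)|$ are left. We modify the chain in two rounds. Each step takes place in an abstract space $R\oplus R'$, where $R\le V$ is spanned by one or two *root blocks*. The summand $R'$ is embedded in $V$ afterwards.

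*Splitting.* For a term $\pm B$, let $R=B$ and $\dim R'=k$. Let $\mathcal M$ and $\mathcal N$ be the sets of lifts of $B$ by $\mathcal G_2$ and by $x^{q^2}+\mathcal G_2$. They are disjoint and have the same boundary, and $B\in\mathcal M$. Replace $B$ by $\mathcal N-(\mathcal M\setminus\{B\})$.

Members of $\mathcal N$ meet $B$ in dimension at most two. Thus each line $T\le B$ lies in one *near block* of $\mathcal N$, which meets $B$ exactly in $T$. The pairing of terms at $T$ becomes a pairing of near blocks.

*Elimination.* Let $B^+-B^-$ be such a pair. Condition (i) below ensures that $B^+\cap B^-=T$. Write $B^\pm=T\oplus K^\pm$. Let $R=B^++B^-$ and $R'=K\oplus H^+\oplus H^-$, where $\dim K=k-2$ and $\dim H^\pm=2$.

Choose isomorphisms $\iota^\pm:K^\pm\to K$, and put $g^\pm(t+v)=\iota^\pm v-v$ for $t\in T$ and $v\in K^\pm$. Let $E^\pm=\operatorname{im}g^\pm\oplus H^\pm$. Let $\mathcal M^\pm$ and $\mathcal N^\pm$ be the sets of lifts of $B^\pm$ along $E^\pm$ by $\mathcal G_2$ and by $g^\pm+\mathcal G_2$. We add the chain
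$$(\mathcal N^+-\mathcal M^+)-(\mathcal N^--\mathcal M^-),$$
whose boundary is zero.

The spaces $B^\pm\oplus E^\pm$ meet $R$ in $B^\pm$ and meet each other in the block $T\oplus K$. This block belongs to both $\mathcal N^+$ and $\mathcal N^-$. So it cancels, as do $B^+$ and $B^-$, and none of the other added blocks contains $T$. Every other line of $B^\pm$ is still covered once with the sign of $B^\pm$.

In both kinds of step there are $q^{O(k)}$ lines outside the root blocks. These are the new lines of the step. Each is covered once with each sign, and each either misses $R$ or meets $R$ in a point of a root block.

*The embedding.* Call a line *blocked* if its class contains a new line of an earlier step. In each step we choose a uniformly random linear map $\theta:R'\to V$, conditioned on the following events.

(i) The map $\theta$ is injective modulo $R+W$. In the first round it is also injective modulo $R+W+B'$, for each earlier near block $B'$ that is paired with a near block of this step.

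(ii) Every new line belongs to a class and is neither old nor blocked.

(iii) The new lines belong to distinct classes.

By (i), a near block at $T$ meets $W$ in $T\cap W$. Also, paired near blocks meet in $T$ and span a space missing $W^*$. Hence the image of $R\oplus R'$ misses $W^*$ in both rounds. If all steps can be carried out, the resulting chain has the required properties.

Suppose that the blocked lines have load at most $q^{n-c_0k/2}$. We claim that (i)–(iii) then hold with probability at least $1/2$, provided $c_0$ is large.

Condition (i) fails with probability at most $q^{O(k)-c_0d}$. A new line has a basis $v,v'$ with $v'\notin R+\langle v\rangle$. The image of $v'$ is uniform and independent of that of $v$. So the probability that (i) holds and (ii) fails is at most $q^{O(k)-c_0k/2}$.

For (iii), let $S$ be the span of two new lines. Then $\dim S\ge3$ and $S\not\le R$. Hence $S$ contains a line $T_0$ and a vector $v\notin R+T_0$: take $T_0\le S\cap R$ if possible, and $T_0\ge S\cap R$ otherwise. Under (i), the image of $T_0$ lies in the span of at most one class. The image of $v$ is uniform and independent of that of $T_0$, so it lies in this span with probability at most $q^{d-n}$. A union bound proves the claim.

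It remains to control the blocked lines. We stop the process if their load exceeds $q^{n-c_0k/2}$. Consider a round whose root blocks have load at most $D$, where $D\ge q^{n-c_0d}$. It has at most $q^nD$ steps.

Given the past, a fixed line becomes new in a step with probability at most $q^{O(k)-n}$ if it meets a root block, and at most $q^{O(k)-2n}$ otherwise. These bounds sum to $q^{O(k)-n}D$ over the round. A class has at most $q^{2d}$ lines. Thus, for a suitable $M=q^{O(d)}$, each step blocks at most $M$ lines through a fixed point, and the bounds on the conditional expectations sum to at most $MD$. Since $D\ge q^{n/2}$, inequality (2) shows that, with positive probability, the round blocks at most $3MD$ lines through every point.

In the first round we take $D=q^{n-c_0d}$. Every near block through a point contains a new line through that point, and a new line lies in at most one near block. So the root blocks of the second round have load at most $3MD$. Altogether the blocked lines have load at most $q^{n-c_0d+O(d)}$. For large $c_0$ this is less than $q^{n-c_0k/2}$, so the process is not stopped. ∎

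## References

[1] A. Beutelspacher, *Partial spreads in finite projective spaces and partial designs*, Math. Z. 145 (1975).

[2] M. Braun, T. Etzion, P. R. J. Östergård, A. Vardy, and A. Wassermann, *Existence of $q$-analogs of Steiner systems*, Forum Math. Pi 4 (2016), e7.

[3] M. Buratti, A. Nakić, and A. Wassermann, *Graph decompositions in projective geometries*, arXiv:1907.03194.

[4] T. Etzion and N. Silberstein, *Codes and designs related to lifted MRD codes*, IEEE Trans. Inform. Theory 59 (2013).

[5] E. M. Gabidulin, *Theory of codes with maximum rank distance*, Probl. Inf. Transm. 21 (1985).

[6] S. Glock, D. Kühn, A. Lo, and D. Osthus, *The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$*, Mem. Amer. Math. Soc. 284 (2023).

[7] D. Heinlein, T. Honold, M. Kiermaier, S. Kurz, and A. Wassermann, *Classifying optimal binary subspace codes of length 8, constant dimension 4 and minimum distance 6*, arXiv:1711.06624.

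[8] D. Heinlein, M. Kiermaier, S. Kurz, and A. Wassermann, *Tables of subspace codes*, arXiv:1601.02864.

[9] D. Heinlein and S. Kurz, *Coset construction for subspace codes*, IEEE Trans. Inform. Theory 63 (2017).

[10] T. Honold, M. Kiermaier, and S. Kurz, *Optimal binary subspace codes of length 6, constant dimension 3 and minimum distance 4*, arXiv:1311.0464.

[11] P. Keevash, *The existence of designs*, arXiv:1401.3665; *A short proof of the existence of designs*, arXiv:2411.18291.

[12] P. Keevash, A. Sah, and M. Sawhney, *The existence of subspace designs*, arXiv:2212.00870.

[13] R. Kötter and F. R. Kschischang, *Coding for errors and erasures in random network coding*, IEEE Trans. Inform. Theory 54 (2008).

[14] S. Kurz, *Alpha-points of a putative binary $q$-analog of the Fano plane*, arXiv:2611.30333.

[15] D. K. Ray-Chaudhuri and N. M. Singhi, *$q$-analogues of $t$-designs and their existence*, Linear Algebra Appl. 114/115 (1989).

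[16] D. Silva, F. R. Kschischang, and R. Kötter, *A rank-metric approach to error control in random network coding*, IEEE Trans. Inform. Theory 54 (2008).

[17] R. M. Wilson, *An existence theory for pairwise balanced designs III*, J. Combin. Theory Ser. A 18 (1975).
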